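# Superfluidity and vortex energy of the dilute Bose gas in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Bose gas with a repulsive interaction of finite range, hard spheres included, at fixed small density $\rho$ and in arbitrarily large volume. We prove that the superfluid fraction of the ground state is positive and tends to $1$ as $\rho\to0$. We also prove that uniform rotation with small angular velocity $B$ raises the energy per particle by an amount of order $B\log(\rho/B)$, as predicted by the Onsager–Feynman theory of quantized vortices.

## 1. Introduction

### 1.1 The problem

Let $v:\mathbb R^3\to[0,\infty]$ be measurable and radial, with finite range and scattering length $a>0$. We use units in which $\hbar=2m=1$ and $v(x)=0$ for $|x|>1$. On the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$ let
$$H_N(A)=\sum_{j=1}^N(-i\nabla_j+A(x_j))^2+V,\qquad V=\sum_{i<j}v(x_i-x_j).$$
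The form domain consists of the $H^1$ functions of finite potential energy. Let $E_N(A)$ be the lowest energy on symmetric functions, and put $\rho=N/L^3$. We consider two vector potentials.

* **Twist:** $A_\theta=\theta e_1/L$. This models a slowly rotating ring. The superfluid fraction is the ratio of $E_N(A_\theta)-E_N(0)$ to $N\theta^2/L^2$, with $L\to\infty$ taken before $\theta\to0$; see [2].
* **Rotation:** $A_B=\frac B2e_3\wedge x$. This is the Hamiltonian of [1] for angular velocity $B$, with a trap that exactly compensates the centrifugal force. We take $L$ to be a multiple of $\sqrt{2\pi/B}$ and use magnetic periodic boundary conditions. Expressions $\exp(\pm i\int A)$ are understood as parallel transports.

### 1.2 Previous results

Lieb, Seiringer and Yngvason [2] proved complete superfluidity in the Gross–Pitaevskii limit, where $\rho a^3\sim N^{-2}$. They left superfluidity at nonzero $\rho a^3$ as an open problem. Lieb and Seiringer [1] derived Gross–Pitaevskii theory, and with it quantized vortices, for rotating gases in the same limit. See [4] for another proof and [5] for the Thomas–Fermi regime. In all these works $\rho a^3\to0$ as $N\to\infty$.

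At fixed density the twist energy is of order $L$. Energy expansions, including the Lee–Huang–Yang formula [6], have errors of order $L^3$ and cannot detect it.

Bose–Einstein condensation was for a long time also restricted to boxes whose size is tied to the density; see [7]. In 2026 it was proved in the thermodynamic limit, together with Bogoliubov's depletion formula [8]. Those theorems concern the one-particle density matrix at $A=0$. Condensation does not in general imply superfluidity [9], and for $A\ne0$ the path integral has complex weights. To my knowledge, none of the lower bounds below was known at any fixed positive density.

### 1.3 Results

The constants below depend only on $v$ and on the indicated parameters. The phrase "for large $L$" allows a threshold that depends on $\theta$ or $B$ and is locally uniform in $\rho$. The bounds therefore hold in the thermodynamic limit.

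**Theorem 1 (superfluidity).**

(a) *There are $c,\rho_0>0$ such that, for $0<\rho<\rho_0$, $0<|\theta|\le\pi$ and large $L$,*
$$c\,\frac{N\theta^2}{L^2}\le E_N(A_\theta)-E_N(0)\le\frac{N\theta^2}{L^2}.$$

(b) *For every $\varepsilon>0$ there are $\rho_\varepsilon,\theta_\varepsilon>0$ such that, for $0<\rho<\rho_\varepsilon$, $0<|\theta|<\theta_\varepsilon$ and large $L$,*
$$E_N(A_\theta)-E_N(0)\ge(1-\varepsilon)\frac{N\theta^2}{L^2}.$$

**Theorem 2 (vortex energy).** *There are $c,C,\rho_0>0$ such that, for $0<\rho<\rho_0$, $0<B<c\rho$ and large $L$,*
$$c\,B\log\frac\rho B\le\frac{E_N(A_B)-E_N(0)}N\le\frac B2\log\frac\rho B+CB.$$

For the ideal gas the middle expression equals $B$. The logarithm is the energy of an array of vortex lines with spacing $B^{-1/2}$ and cores of the size of the healing length [10].

I do not prove that the superfluid fraction equals exactly $1$ at fixed density, nor that the constant $\frac12$ in Theorem 2 is optimal. Both are expected.

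### 1.4 Method and conventions

We give almost every particle two alternative trajectories in the Feynman–Kac representation. After a suitable conditioning, the choices between them are exactly independent fair signs. By Bose symmetry, the wave function sees these signs only through cell occupation numbers. The complex path integral is then bounded by the Wiener-algebra norm of an explicit polynomial (Section 3). This norm is submultiplicative, so cancellations in different thin tubes multiply. Closed tubes give Theorem 1. Open tubes, selected on all scales by a topological argument, give Theorem 2.

Several ideas come from earlier work. The adjustment of the particle number in Section 2.3, and the use of energy increments to bound correlations, come from [1]. The relation between superfluidity and winding paths is due to Pollock and Ceperley [11]. Second moments over unpredictable paths go back to [12]; see also [13, 14]. The condensation proofs [8] use such paths with detours, paired shifted configurations, and joint bounds on defects obtained from particle insertion and removal. Sections 2 and 5 share these ideas, but no result of [8] is used.

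Put $\xi=\rho^{-1/2}$. We fix parameters in the order
$$\varepsilon,\ \kappa,\ c_1,\ \eta,\ \delta,\ n_0,\ \kappa',$$
with $n_0$ large and the others small. For Theorems 1(a) and 2 take $\varepsilon=\frac12$. After that, $\rho$ and $B/\rho$ are taken small and $L$ large, and $o(1)$ refers to this last step. For a twist we set $B=0$.

In Section 2, constants $c,C$ depend only on $v$. In Sections 3–4 they may also depend on $\varepsilon$, and in Sections 5–7 also on $\kappa,c_1,\eta$. Further dependence is shown by subscripts. Constants in $O(\cdot)$ are absolute.

## 2. Upper bounds and estimates on the ground state

### 2.1 Tools

We use two published energy bounds [3, Theorems 2.2 and 2.4]. Consider $k$ particles in a cube of side $l$, with $Y=ka^3/l^3$ small.

* The periodic ground state energy is at most $4\pi ak^2l^{-3}(1+CY^{1/3})$.
* The Neumann ground state energy is at least $4\pi ak^2l^{-3}(1-CY^{1/17})$, provided $l/a\ge CY^{-6/17}$.

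The Neumann energy $e_Q(k)$ of a cube $Q$ is superadditive in $k$. Hence, for fixed $p\ge1$, side comparable to $\xi$, and $k=x\rho|Q|$,
$$e_Q(k)\ge4\pi a\rho^2|Q|\cdot\begin{cases}x^2-o(1),&x\le p,\\(1-o(1))\,px/2,&x\ge p.\end{cases}\tag{2.1}$$

Write $\mathcal N(f)=\sum_if(x_i)$ and $\nabla^A=\nabla+iA$. We need three operations on states.

*Tilting.* If $\Psi$ is a ground state with energy $E$ and $G$ is real, symmetric and Lipschitz, the normalized state $\Phi\propto e^{G/2}\Psi$ satisfies
$$\langle H\rangle_\Phi=E+\tfrac14\langle|\nabla G|^2\rangle_\Phi.\tag{2.2}$$

*Deletion.* Let $\chi,\tilde\chi$ be real Lipschitz functions with $\chi^2+\tilde\chi^2=1$. For each set $J$ of particles, multiply $\Phi$ by $\prod_{i\in J}\tilde\chi(x_i)\prod_{i\notin J}\chi(x_i)$ and trace out $J$. The sum over $J$ is a bosonic state in which on average $\langle\mathcal N(\tilde\chi^2)\rangle_\Phi$ particles have been deleted. By the IMS formula its energy is
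$$\begin{aligned}\langle H\rangle_\Phi&+\langle\mathcal N(|\nabla\chi|^2+|\nabla\tilde\chi|^2)\rangle_\Phi-\sum_i\|\nabla^A_i(\tilde\chi(x_i)\Phi)\|^2\\&-\Big\langle\sum_{i<j}v(x_i-x_j)\big(1-\chi(x_i)^2\chi(x_j)^2\big)\Big\rangle_\Phi.\end{aligned}\tag{2.3}$$

*Insertion.* At $A=0$, trial functions need not be symmetric. For $M<N$, multiply an $M$-particle ground state by $F(y,X)=\min\{1,(\operatorname{dist}(y,X)-1)_+\}$. Since $\int F^2dy\ge L^3/2$ and $\int|\nabla F|^2dy\le CM$, the ground state representation gives
$$E_{M+1}(0)-E_M(0)\le C_1\rho.\tag{2.4}$$

### 2.2 The upper bounds

For the twist, use a real ground state of $H_N(0)$ as trial function.

For rotation, take the lowest Landau level theta function with one simple zero in each square of side $\sqrt{2\pi/B}$. Let $u$ be its phase, and put $U=|\nabla^Au|^2$. At distance $r$ from the lines of zeros, $U\le r^{-2}+C\sqrt B/r$.

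Let $E_M'$ be the ground state energy of $H_M(0)+\mathcal N(U)$ with particles excluded from $\{r<\xi\}$. Multiplying a real ground state by $\prod u(x_i)$ shows that $E_N(A_B)\le E_N'$.

Take $\chi=0$ for $r\le\xi$ and $\chi=1$ for $r\ge2\xi$. Insertion with $\chi(y)F(y,X)$ gives $E'_{M+1}-E'_M\le C\rho$ for $M<N$. Deletion from a translation invariant mixture of ground states of $H_N(0)$ then gives
$$E_N'-E_N(0)\le\rho\int\big(U\chi^2+|\nabla\chi|^2+|\nabla\tilde\chi|^2+C\rho\tilde\chi^2\big)\le N\Big(\frac B2\log\frac\rho B+CB\Big).$$

### 2.3 Adjusting the particle number

Let $N'$ minimize $E_M(A)-2C_1\rho M$ over $0\le M\le N$. By (2.4),
$$E_N(A)-E_N(0)\ge E_{N'}(A)-E_{N'}(0)+C_1\rho(N-N').$$
The diamagnetic inequality and the upper bounds give $N'=(1-o(1))N$. It therefore suffices to prove the lower bounds for $N'$.

We rename $N'$ as $N$ and keep $\rho$, so that $N=(1-o(1))\rho L^3$. Put
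$$E=E_N(A),\qquad\mathcal E=E-E_N(0),$$
and fix a normalized ground state $\Psi$ of $H_N(A)$. Then $E=(4\pi a+o(1))\rho N$.

Tracing out one particle shows that $E_M(A)/M$ is nondecreasing in $M$. Together with the choice of $N'$, this gives
$$E_{N-r+s}(A)\ge E-C\rho r+c\rho s\qquad(0\le r\le N,\ s\ge0).\tag{2.5}$$

### 2.4 Particle counts

**Lemma 1.**

(a) *The $k$-point correlation functions of $|\Psi|^2$ are at most $(C\rho)^k$, for all $k$.*

(b) *There are $D,c_0>0$ with the following property. Partition $\Lambda$ into equal cubes $Q$, called blocks, with side in $[D\xi,2D\xi]$. The $|\Psi|^2$-probability that $s$ given blocks each contain fewer than $2c_0\rho|Q|$ particles is at most $e^{-2c_0\rho|Q|s}$.*

(c) *Partition $\Lambda$ into equal cubes of side comparable to $\xi$, with particle counts $N_Q$. If $\langle H\rangle_\Phi\le E+\gamma\rho N$ with $\gamma\le1$, then $\langle\sum_Q|N_Q-\rho|Q||\rangle_\Phi\le(C\sqrt\gamma+o(1))N$.*

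*Proof.* (a) We first show that
$$\Big\langle\prod_i(1+f(x_i))\Big\rangle_\Psi\le e^{C\rho\int f}\qquad\text{if }f>0,\ |\nabla f|\le f/\xi.\tag{2.6}$$
For $0<s\le1$, tilt with $G_s=\mathcal N(\log(1+sf))$ and put $w=sf/(1+sf)$. Both $|\nabla w|$ and $|\nabla\log(1+sf)|$ are at most $w/\xi$. Delete with $\tilde\chi^2=w/2$. Equations (2.2), (2.3), (2.5) and the diamagnetic inequality give
$$\int\Big(\sum_iw(x_i)\big|\nabla_i|\Phi|\big|^2+\sum_{i<j}w(x_i)v(x_i-x_j)|\Phi|^2\Big)\le C\rho\langle\mathcal N(w)\rangle_\Phi.$$
On cubes with side in $[\xi,2\xi]$, $w$ varies by a bounded factor, and (2.1) gives $e_Q(k)\ge\pi ap\rho(k-p\rho|Q|)$. So the left side is at least
$$cp\rho\langle\mathcal N(w)\rangle_\Phi-C_p\rho^2\int w.$$
Taking $p$ large yields $\langle\mathcal N(w)\rangle_\Phi\le C\rho s\int f$. This expectation equals $s\,\partial_s\log\langle e^{G_s}\rangle_\Psi$, and (2.6) follows.

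Let $u(y_1,\dots,y_k)$ be the square root of the $k$-point function. Test the eigenvalue equation with $\varphi\Psi/(u^2+t^2)^{1/2}$, where $\varphi\ge0$ depends on the first $k$ variables. Drop the interactions involving these variables, use $E_{N-k}(A)\ge E-C\rho k$, and let $t\to0$. This gives Kato's inequality $-\Delta u\le C\rho ku$. Hence $u^2\le e^{Ck}e^{\xi^2\Delta}u^2$.

The one-particle heat kernel at time $\xi^2$ is at most $C\rho f_0$, where $f_0(x)=(\rho\xi^3)^{-1}e^{-|x|/\xi}$. With $f=\sum_jf_0(\cdot-y_j)$ we obtain
$$u(y)^2\le(C\rho)^k\Big\langle\prod_i(1+f(x_i))\Big\rangle_\Psi.$$
Since $\rho\int f\le Ck$, (2.6) proves (a).

(b) Let $f$ be a sum of bumps, one in each given block, with $0\le f\le1$ and $|\nabla f|^2\le C\rho f$, and with $f=1$ on the concentric cubes of half the side. Tilt with $-t\mathcal N(f)$, $0\le t\le1$. Delete with $\chi=0$ on the concentric cubes of a quarter of the side, and $\chi=1$ outside the half-side cubes.

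In each concentric cube $Q'$ of one eighth of the side we now place a new state. Take a translation invariant periodic ground state of $k=\lfloor\lambda\rho|Q'|\rfloor$ particles and apply deletion near the faces. We can keep at least $k/2$ particles on average, with energy at most $C(\lambda+D^{-2})\rho k$. In a suitable gauge $|A|^2=o(\rho)$ on the block, so the field adds only $o(\rho k)$.

For $\lambda$ small and $D$ large, (2.2), (2.3) and (2.5) now give $C\rho\langle\mathcal N(f)\rangle_\Phi\ge c\rho^2|Q|s$. Integration in $t$ yields $\langle e^{-\mathcal N(f)}\rangle_\Psi\le e^{-4c_0\rho|Q|s}$. Apply Markov's inequality.

(c) With $p=8$, (2.1) gives
$$e_Q(k)\ge4\pi a\rho^2|Q|\big(2x-1+\min\{(x-1)^2,|x-1|\}-o(1)\big).$$
Sum over the cubes, compare with $E$, and use Cauchy–Schwarz. ∎

## 3. Reduction to a lattice problem

### 3.1 The path measure

Let $W$ be Wiener measure on $\Lambda$ with generator $\Delta$ and with Lebesgue measure as its one-time marginal. Displacements refer to lifts of paths to $\mathbb R^3$. The Feynman–Kac–Itô formula [15] holds for our $v$, by monotone approximation with bounded potentials. It gives
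$$|\Psi|\le e^{t(E-H_N(0))}|\Psi|.\tag{3.1}$$

For $t\le\xi^2$, define a measure on paths $X_s=(\omega_1(s),\dots,\omega_N(s))$, $|s|\le t$, by
$$dP_t=|\Psi(X_{-t})|\,|\Psi(X_t)|\exp\Big(2tE_N(0)-\int_{-t}^tV(X_s)\,ds\Big)\prod_idW(\omega_i).$$
Its mass is at most $1$, and
$$P_t(X_{-t}\in\mathcal B)\le\|1_{\mathcal B}\Psi\|.\tag{3.2}$$
Drop the interactions involving $k$ chosen paths, and bound the remaining semigroup by its norm. By (2.4) and Lemma 1(a), for $f\ge0$,
$$\int\sum_{i_1,\dots,i_k\text{ distinct}}f(\omega_{i_1},\dots,\omega_{i_k})\,dP_t\le(C_0\rho)^k\int f\,dW^{\otimes k}.\tag{3.3}$$
In particular $\int\prod_i(1+f(\omega_i))\,dP_t\le\exp(C_0\rho\int f\,dW)$.

We use two times, $T=\kappa\xi^2$ and a much smaller $\tau\in[\kappa'\xi^2,4\kappa'\xi^2]$. By (3.1), on events determined by $[-\tau,\tau]$,
$$P_\tau\le e^{2(T-\tau)\mathcal E}P_T.\tag{3.4}$$

### 3.2 Cells, edges and labels

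Let $h(s)=(1-|s|/\tau)_+$, and define
$$\omega^\circ=\omega-h\cdot\Big(\omega(0)-\frac{\omega(-\tau)+\omega(\tau)}2\Big),\qquad\omega^z=\omega^\circ+h\cdot(z-\omega^\circ(0)).$$
We call the position at time $0$ the *midpoint*, so $\omega^z$ has midpoint $z$. Under $W$, given $\omega^\circ$, the vector $(\omega(0)-\omega^\circ(0))/\sqrt\tau$ has the standard Gaussian density $g$. Let $\mathcal O$ be the event $\sup_{|s|\le\tau}|\omega^\circ(s)-\omega^\circ(0)|\le K_0\sqrt\tau$. Its probability $p_{\mathcal O}$ depends only on $K_0$.

Choose $K_0$ and a finite set of lengths $d\in\{d_0,3d_0,\dots,(2k_0+1)d_0\}$. For each *type* $\alpha=de_j$, $j=1,2,3$, choose a nonzero, nonnegative, compactly supported Lipschitz function $\psi_\alpha$. With $\bar p_\alpha=2p_{\mathcal O}\int\psi_\alpha$, we require
$$\sum_\alpha\big(\psi_\alpha(x)+\psi_\alpha(x-\alpha)\big)<g(x),\qquad\sum_d\bar p_{de_1}\frac{d^2}4\ge1-\varepsilon.\tag{3.5}$$
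To achieve this, let $\psi_{de_1}$ approximate from below the function
$$\min\{g(x),g(x+de_1)\}\,1(|x_1+d/2|<d_0/2).$$
For $d_0$ small and $k_0d_0$, $K_0$ large, the second sum in (3.5) is then close to $\int x_1^2g=1$. Take the remaining $\psi_\alpha$ to be very small bumps.

Choose $\tau$ so that $L/(d_0\sqrt\tau)$ is $(2k_0+1)!$ times a power of two. Choose $b$ so that $d_0\sqrt\tau/b$ is an integer and
$$n:=\rho b^3\in[n_0,2n_0].$$
Both $1/b$ and $b/\sqrt\tau$ are $o(1)$. Partition $\Lambda$ into *cells* of side $b$, identified with their corners. An *edge* of type $\alpha$ is a pair of cells $e=(x,x+\sqrt\tau\alpha)$. Put
$$p_e(\omega)=1_{\mathcal O}\,1(\omega(0)\text{ lies in a cell of }e)\,\frac{\psi_\alpha((x-\omega^\circ(0))/\sqrt\tau)}{g((\omega(0)-\omega^\circ(0))/\sqrt\tau)}.$$
By (3.5) and uniform continuity, $\sum_ep_e\le1-c$. The measure $p_eW$ has mass $\bar p_\alpha b^3$. Its key property is:

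> Under $p_eW$, the midpoint is uniform on the two cells of $e$ and independent of $\omega^\circ$.

Independently give particle $i$ the *label* $e$ with probability $p_e(\omega_i)$, and no label with the remaining probability. Let $m_e$ be the number of particles with label $e$.

A labelled particle is *attached* to its two cells and carries one *point* in each: its midpoint, and a new independent uniform point in the other cell. Its *sign* $\sigma_i$ is $-1$ or $+1$ according as the midpoint is in the first or the second cell. We include these variables in $P_t$. Estimate (3.3) remains valid for them.

### 3.3 Exact independence

A cell is *crowded* if more than $C_2n$ particles are attached to it; $C_2$ is fixed in Section 4. A labelled particle is *movable* if neither of its cells is crowded.

The *variants* of a movable particle $i$ are the paths $\omega_i^z$, where $z$ is any point carried by a movable particle in either cell of $i$. Every other particle has its actual path as its only variant. Two paths *collide* if they come within distance $1$ at a common time.

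A cell is *dirty* if a variant of a movable particle attached to it collides, during $[-\tau,\tau]$, with a variant that belongs to another particle and has a different midpoint. A cell is **bad** if it is crowded, or dirty, or lies on an edge with $m_e<c_1n$. Otherwise it is **good**. An edge is good if both its cells are good.

Associate to each cell a variable $\zeta_x$ on the unit circle. For a function of these variables, let $\|\cdot\|$ be the sum of the absolute values of its Fourier coefficients. This norm is submultiplicative.

Let $q=1$ for rotation and $q\in\{1,2\}$ for a twist. For nearby points put $u_{xy}=\exp(-iq\int_{[x,y]}A)$. Define
$$f_e=\Big(\frac{\zeta_x+u_{xy}\zeta_y}2\Big)^{m_e}\quad\text{for }e=(x,y),\qquad\mathcal Z=\Big\|\prod_{e\text{ good}}f_e\Big\|.$$
Note that $\|f_e\|=1$.

**Proposition 2.** *We have*
$$e^{-2\tau\mathcal E}\le e^{CB\tau N}\int\mathcal Z\,dP_\tau,\qquad e^{-2T\mathcal E}\le e^{CB\tau N}\int\mathcal Z\,dP_T.\tag{3.6}$$

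*Proof.* The second inequality follows from the first and (3.4).

Let $F=\bar\Psi/|\Psi|$, extended to be unimodular and symmetric where $\Psi=0$. Let $U^\pm(\omega)=\exp(i\int A\circ d\omega)$, with the integral running from time $0$ to time $\pm\tau$. Put $U=U^-$ if $q=1$, and $U=U^-U^+$ if $q=2$.

In the identity $1=\int(F\Psi)^2$, insert the Feynman–Kac–Itô representation of $\Psi=e^{\tau(E-H_N(A))}\Psi$ in $q$ of the two factors. If $q=1$, bound the other factor by (3.1). This gives
$$e^{-2\tau\mathcal E}\le\Big|\int F(X_0)^q\,\Theta(X_{-\tau},X_\tau)\prod_iU(\omega_i)\,dP_\tau\Big|,\qquad|\Theta|=1.\tag{3.7}$$

Suppose $p_e(\omega)>0$. Let $x$ be the first cell of $e$, and let $y$ be the cell containing $z=\omega(0)$. Put $U_e(\omega)=U(\omega^x)\,u_{xy}\,u_{yz}$. For a twist, $U_e=U$.

For rotation, the ratio $U_e/U$ is given by the flux between $\omega^x$ and $\omega^z$, closed up by the two segments. These paths differ by $h\cdot(z-x)$. Integration by parts and $\mathcal O$ bound the enclosed signed area by $C\tau$, so $|U_e-U|\le CB\tau$. Therefore
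$$U=\sum_ep_eU_e+\Big(1-\sum_ep_e\Big)U',\qquad|U'|\le1+CB\tau.$$
In (3.7) we may thus replace $U$ by $U_e$ for a particle with label $e$, and by $U'$ for an unlabelled particle.

Now condition on:

* all labels, and the paths of all particles that are not movable;
* $\omega_i^\circ$ for each movable particle;
* in each cell, the unordered set of points carried by movable particles.

This determines $X_{\pm\tau}$, all variants, and the bad cells. What remains is the signs of the movable particles and, in each cell, the bijection between attached movable particles and points. Without the factor $e^{-\int V}$, these variables are independent and uniform.

Condition further on the bijections in bad cells and on the signs belonging to edges that are not good. The remaining variables affect only movable particles attached to good cells. None of these particles interacts during $[-\tau,\tau]$, whatever the values of the variables. So the remaining variables are independent and uniform under $P_\tau$ as well.

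In a good cell, the points actually occupied by movable particles form a uniformly random subset, whose size is determined by the signs. Since $F$ is symmetric, the product of $F(X_0)^q$ and the factors $u_{yz}$ depends only on these subsets. Its average over the bijections is a function of the cell occupation numbers, of modulus at most $1$.

The only other nonconstant factor is $\prod_{i:\sigma_i=1}u_{e_i}$, where $e_i$ is the label of $i$. Its expectation on the event of given occupation numbers is the corresponding coefficient of $\prod_{e\text{ good}}f_e$. The conditional expectation in (3.7) therefore has modulus at most $(1+CB\tau)^N\mathcal Z$. ∎

## 4. The random lattice

Call a random set *$\delta$-sparse* if, for every fixed set $S$, the $P_T$-measure of the event that it contains $S$ is at most $\delta^{|S|}$. A union of two $\delta$-sparse sets is $2\sqrt\delta$-sparse. The endpoints of a $\delta$-sparse set of edges form a $C\sqrt\delta$-sparse set of cells.

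**Proposition 3.** *There are $\kappa,c_1>0$ such that, for every $\delta>0$, the bad cells are $\delta$-sparse once $n_0$ is large and then $\kappa'$ is small.*

### 4.1 A collision estimate

For a path on $[-t,t]$, $t\ge1$, let $N_j$ be the number of unit balls needed to cover it during the $j$-th unit time interval. Call a probability law *regular* if $\mathbb EN_j^k\le(Ck)^k$ for all $j,k$.

Brownian motion is regular, by the strong Markov property at successive exit times from small balls. A bridge is a Brownian motion plus a linear function with Gaussian slope. So bridges of duration at least $1$ and bounded mean velocity are regular too.

A measure on paths has *density at most $\mu$* if it is dominated by $\mu\int_\Lambda\lambda_x\,dx$, where $\lambda_x$ is the translate by $x$ of a regular law.

**Lemma 4.** *Let $\nu,\nu'$ have density at most $\mu$, and let $\nu$ be $M$ times a regular law. Consider a random finite family of paths, some of them marked. Let "tied" be a symmetric relation on the family, of degree at most $\Gamma$, where $\Gamma\ge1$.*

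*Suppose the joint intensity of $j$ marked and $j'$ further members, all distinct and pairwise untied, is at most $\nu^{\otimes j}\otimes\nu'^{\otimes j'}$. If $\mu t$ is small, the event that at least $s$ marked members collide with another member not tied to them has measure at most*
$$e^M(C\mu t)^{cs/\Gamma^2}.$$

*Proof.* The translations of $\omega$ that collide with $\omega'$ have volume at most $C\sum_jN_j(\omega)N_j(\omega')$. Put $N_*=\sum_jN_j$. Then $\nu(\text{collision with }\omega')\le C\mu N_*(\omega')$. By Hölder's inequality,
$$\int1(\omega,\omega'\text{ collide})\,N_*(\omega')^{k-1}d\nu'(\omega')\le\mu N_*(\omega)(Ck)^kt^{k-1}.$$
Consequently the intensity of stars with $k$ marked leaves satisfies
$$\frac1{k!}\int\nu(\text{collision with }\omega')^k\,d\nu'(\omega')\le M(C\mu t)^k.\tag{4.1}$$

On the event in question, choose a partner for each of $s$ marked members. Colour the members independently "leaf" or "centre", each with probability $1/(4\Gamma)$, and leave the rest blank. Keep a chosen member if it is a leaf, its partner is a centre, and all members tied to either are blank. This has probability at least $c/\Gamma^2$. So there is a forest of disjoint stars, with pairwise untied members and at least $cs/\Gamma^2$ leaves.

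Give each such forest the weight $(2C\mu t)^{-\#\text{leaves}}$. By (4.1), the expected total weight is at most $\exp(M\sum_{k\ge1}2^{-k})=e^M$. Apply Markov's inequality. ∎

### 4.2 Proof of Proposition 3

**Crowded cells.** Apply the exponential form of (3.3) with $f=(e^2-1)1(\text{attached to }S)$. The event that all cells of $S$ are crowded has measure at most $e^{(C-C_2)n|S|}$. Fix $C_2=C+1$.

**Poor blocks.** A *supplier* of a block $Q$ is a particle with $\omega(-T)\in Q$ and $|\omega(T)-\omega(-T)|\le\xi$. Call $Q$ *poor* if it has fewer than $c_0\rho|Q|$ suppliers.

A poor block either contains fewer than $2c_0\rho|Q|$ particles at time $-T$, or contains at least $c_0\rho|Q|$ non-suppliers. The first alternative is controlled by Lemma 1(b) and (3.2). The second is controlled by (3.3), since the non-suppliers have intensity at most $C\rho|Q|e^{-c/\kappa}$. For small $\kappa$ the poor blocks are therefore $e^{-c\rho|Q|}$-sparse.

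Assign each edge to the block of its first endpoint. A block has at most $C|Q|/b^3$ edges, so the edges in poor blocks are $e^{-cn}$-sparse.

**Edges with few particles.** Fix $s$ edges. Let $\mathcal A$ be the event that each has $m_e<c_1n$ and lies in a block that is not poor.

On $\mathcal A$, make $k=2\lfloor c_1n\rfloor$ *attempts* for each edge $e$. An attempt picks a supplier of the block, uniformly among those not yet picked. If $c_1$ is small, at least $c_0\rho|Q|/2$ suppliers are always available. The attempt then proposes a path with the supplier's lifted endpoints $x,y$. On $[-\tau,\tau]$ this path has the normalized law $p_eW$, and Brownian bridges join it to $x$ and $y$. Call this law $\lambda_{e,x,y}$.

Apply Lemma 4 to the original and the proposed paths. Mark the proposed paths, and tie each to its supplier, so that $\Gamma=1$. Untied members involve distinct particles, so (3.3) bounds their joint intensity by a product. In this product, each attempt contributes at most $C$ times the following regular law:

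* the midpoint is uniform in the two cells of $e$;
* the middle part is Brownian, conditioned to stay within $C\sqrt\tau$ of the midpoint;
* $x$ is uniform within distance $5D\xi$ of the midpoint;
* $y-x$ is Gaussian, conditioned on $|y-x|\le\xi$;
* bridges complete the path.

The bridges have mean velocity $o(1)$, and the constants do not depend on $\kappa$, $n$ or $\tau$. Summing over the attempts, we can take $M\le Cks$ and $\mu\le Ck/b^3+C_0\rho\le C\rho$.

Say that an attempt *fails* if it collides during $[-T,T]$ with a member not tied to it. The event that at least half of the attempts fail has measure at most
$$e^{Cks}(C\kappa)^{cks}\le2^{-ks}.$$
This fixes $\kappa$.

Next fix a set $J$ of $ks/2$ attempts, and suppose none of them fails. Replace the paths of their suppliers by the proposed paths, and give these the corresponding labels. This preserves $X_{\pm T}$ and does not increase $\int V$.

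Let $W_{xy}$ be the bridge law on $[-T,T]$. On the support of $p_e$, its marginal on $[-\tau,\tau]$ has density at least $c_\kappa\xi^{-3}$ with respect to $W$. Hence
$$\lambda_{e,x,y}\le C_\kappa\xi^3b^{-3}\,p_eW_{xy}.$$
Integrate out the old bridges and labels of these suppliers, which have total mass $1$. In the new configuration each of the $s$ edges has at most $3c_1n$ particles. So there are at most $(3c_1n)^{|J|}$ possibilities for the identities of the suppliers. The measure of the event that $\mathcal A$ holds and no attempt in $J$ fails is thus at most
$$\Big(\frac2{c_0\rho|Q|}\cdot\frac{C_\kappa\xi^3}{b^3}\cdot3c_1n\Big)^{|J|}\le(C'_\kappa c_1)^{ks/2}.$$
Fix $c_1\le1/(16C'_\kappa)$ and sum over the at most $2^{ks}$ sets $J$. We obtain $P_T(\mathcal A)\le2\cdot2^{-ks}$.

**Dirty cells.** A variant is built from at most two particles: one provides $\omega^\circ$ and one provides the midpoint. Tie two variants if they use a common particle. Since movable particles avoid crowded cells, $\Gamma\le Cn$.

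Under the dominating measure in (3.3), the points in a cell are uniform, with total intensity at most $Cn$. By the key property of $p_eW$, pairwise untied variants therefore have joint intensity at most a product of copies of $Cn\rho W$.

Fix a set $S$ of cells, and mark the variants whose midpoint lies in $S$ or in a cell joined to $S$ by an edge. Then $M\le Cn^2|S|$. If every cell of $S$ is dirty because of an untied pair, at least $|S|/2$ marked variants collide. By Lemma 4 with $t=\tau$, this has measure at most
$$e^{Cn^2|S|}(Cn\kappa')^{c|S|/n^2}.$$

Finally, suppose a cell $x$ is dirty because of a tied pair. The pair uses at most three particles, all attached within graph distance $3$ of $x$. Its two variants come from different particles and use different points. So the pair has intensity at most $C_n\rho^2\,W\otimes W$, with midpoints in boundedly many cells.

Two Brownian paths with midpoints $z,z'$ collide with probability at most $C/|z-z'|$. The total intensity of such pairs at $x$ is thus at most $C_n/b=o(1)$. Any set $S$ contains $c|S|$ cells at mutual graph distance greater than $8$, and their pairs use disjoint sets of particles. By (3.3), these dirty cells are $o(1)$-sparse.

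Taking $n_0$ large and then $\kappa'$ small makes each of the sets above as sparse as we wish. ∎

### 4.3 Typical multiplicities

**Lemma 5.** *Let $\gamma>0$. If $n_0$ is large and $\kappa'$ is small, there is $c'>0$, independent of $L$, such that*
$$P_\tau\Big(\sum_e|m_e-\bar p_{\alpha(e)}n|>\gamma N\Big)\le e^{-c'N}.$$

*Proof.* Let $\mathbb P_X$ be the law of independent labelled Brownian paths started from $X$ at time $-\tau$. For $e=(x,x+\sqrt\tau\alpha)$,
$$\mathbb E_Xm_e=\sum_ib^3\tau^{-3/2}k_\alpha\big((x-x_i)/\sqrt\tau\big),$$
where $k_\alpha$ is a fixed compactly supported Lipschitz function with integral $\bar p_\alpha$.

Put $G(X)=\sum_e|\mathbb E_Xm_e-\bar p_\alpha n|$. Then $|\nabla G|^2\le CN/\tau$. For a partition into cubes of side about $\lambda\sqrt\tau$, with $\lambda\le1$,
$$G\le C\lambda N+C\sum_Q|N_Q-\rho|Q||.$$
Fix $\lambda$ small. By (2.2) and Lemma 1(c), there is $s_0>0$ such that the state tilted by $sG$ has $\langle G\rangle\le\gamma N/6$ for $0\le s\le s_0$. Hence $\langle e^{s_0G}\rangle_\Psi\le e^{s_0\gamma N/6}$. By (3.2), the event $G(X_{-\tau})>\gamma N/3$ has exponentially small measure.

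Now let $G(X)\le\gamma N/3$. There are at most $CN/n$ edges, so
$$\mathbb E_X\sum_e|m_e-\mathbb E_Xm_e|\le\sum_e(\mathbb E_Xm_e)^{1/2}\le CN/\sqrt n\le\gamma N/3.$$
One particle changes the sum in the lemma by at most $2$. The bounded differences inequality [16] bounds the $\mathbb P_X$-probability of the event by $e^{-\gamma^2N/18}$.

Dropping $V$ and using Cauchy–Schwarz, the corresponding $P_\tau$-measure is at most $\exp(2\tau E_N(0)-\gamma^2N/36)$. This is exponentially small because $\tau E_N(0)\le C\kappa'N$. ∎

## 5. Cancellation in a tube

For each length $d$, the edges of types $de_1,de_2,de_3$ split the cells into $(d\sqrt\tau/b)^3$ *layers*. Each layer is a nearest-neighbour discrete torus of side $\ell=L/(d\sqrt\tau)$. Within a layer we use lattice units and call cells *sites*. We use two kinds of tube.

* A **closed tube** is the product of the cycle in direction $e_1$ with a square of side $w=\lceil K\sqrt\ell\rceil$, where $K\ge4$. Its length is $r=\ell$.
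* An **open tube** has endpoints $x,y$ with $r=|x_3-y_3|\ge|x-y|/100$. It consists of the sites within distance $\sqrt r$ of the segment $[x,y]$. Put $\zeta_{\mathcal T}=u_{xy}\zeta_y/\zeta_x$.

Let $f_{\mathcal T}$ be the product of the $f_e$ over the good edges of the layer inside the tube $\mathcal T$. Put $\tilde m_e=\max\{m_e,c_1n\}$. Let $\phi=Bd^2\tau$ be the flux through a horizontal plaquette.

**Lemma 6.** *Fix a small $\eta>0$. Let $\delta$ be small, then $n_0$ large, then $r$ large. For each tube there is a random variable*
$$R_{\mathcal T}=\sum_{S\subset\mathcal T}a_S\,1(\text{all sites of }S\text{ are bad}),$$
*with deterministic $a_S\ge0$ and $\sum a_S\delta^{|S|}\le C\delta$, which has the following properties.*

(a) *Let $\mathcal T$ be closed, $A=A_\theta$ and $R_{\mathcal T}<1$. Suppose $\beta>0$ satisfies*
$$K^2\beta^2\ge(1+O(1/K))\operatorname*{avg}_{e\subset\mathcal T,\ e\parallel e_1}\frac1{\tilde m_e}+\frac{O(\eta^2/c_1)+C/n+R_{\mathcal T}}n.\tag{5.1}$$
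*Then*
$$\|f_{\mathcal T}\|\le\frac{4\beta}{|e^{iq\theta}-1|},\qquad\|f_{\mathcal T}\|\le2\beta+\Big(1+\frac{\sin^2q\theta}{4\beta^2}\Big)^{-1/2}.\tag{5.2}$$

(b) *If $\mathcal T$ is open, $A=A_B$ and $\phi r^2\le1$, then*
$$\|(\zeta_{\mathcal T}-1)f_{\mathcal T}\|\le Cn^{-1/2}+2R_{\mathcal T}.$$

By Proposition 3, any $s$ disjoint tubes satisfy
$$\int\prod_{\mathcal T}(t+R_{\mathcal T})\,dP_T\le(t+C\delta)^s\qquad(t\ge0).\tag{5.3}$$

*Proof of Lemma 6.* **Step 1: a random path.** Let $Z_{kj}$ be independent and uniform in $[-1,1]^2$. For $0\le t\le r$ put
$$Y(t)=\eta\sum_{k\ge0:\ 2^{3k/4}\le\sqrt r}2^{3k/4}\sum_{1\le j\le2^{-k}r-1}Z_{kj}\,(1-|2^{-k}t-j|)_+.$$
Then $Y(0)=Y(r)=0$, $|Y|\le\sqrt r/2$, and $Y$ has Lipschitz constant $O(\eta)$.

In an open tube, add $Y$ horizontally to the segment $[x,y]$. In a closed tube, add it transversally to a line in direction $e_1$, chosen independently and uniformly in the concentric square of side $w-2\sqrt\ell$. At integer $t$, round the transverse coordinates down. Join successive sites by one longitudinal step followed by a shortest sequence of transverse steps. Call the resulting path $\gamma$.

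For two independent copies put
$$I=\sum_{z\in\gamma,\ z'\in\gamma'}e^{-|z-z'|}.$$
Set $\iota=1$ for an open tube and $\iota=K^{-2}$ for a closed one. We claim that
$$\mathbb EI^k\le k!\,C^k\iota\qquad(k\ge1).\tag{5.4}$$

Since slopes are bounded, $I\le C\sum_tI_t$, where $I_t=e^{-c\,d_t}$ and $d_t$ is the transverse distance between the two curves at time $t$. Condition on the lines and on the variables whose tents begin before time $s$. These determine the curves up to time $s$.

For $t>s$, take the largest available $k$ with $2^{k+1}\le\min\{t-s,r-t\}$, if there is one. The tent of this scale nearest to $t$ has not been conditioned on, and has height at least $\frac12$ at $t$. So the conditional density of $Y(t)$ is at most
$$C\big(\min\{t-s,r-t\}^{-3/2}+r^{-1}\big).$$
Only boundedly many $t$ admit no such $k$. Hence the conditional expectation of $\sum_{t\ge s}I_t$ is at most $C$. Also $\mathbb E\sum_tI_t\le C\iota$; in the closed case this follows from the uniform choice of the line. Ordering the times in $(\sum_t I_t)^k$ and conditioning successively proves (5.4).

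**Step 2: detours.** A *cluster* is a component of the bad sites of $\mathcal T$, where sites at sup-distance $1$ are adjacent. Call $\mathcal T$ *obstructed* if it contains a connected bad set $S$ with $|S|\ge\log^2r$, or one within distance $2|S|$ of an endpoint.

Let $R^{(1)}$ be the sum of $1(S\text{ bad})$ over all such connected sets. It is at least $1$ if $\mathcal T$ is obstructed. A given site lies in at most $C^k$ connected sets of size $k$. So replacing $1(S\text{ bad})$ by $\delta^{|S|}$ turns $R^{(1)}$ into at most $C\delta$, for large $r$.

Suppose $\mathcal T$ is not obstructed, and fill the holes of the clusters. Filled clusters are nested or disjoint, and they do not contain the endpoints. We use the boundary connectivity theorem [17]: for a finite subset of $\mathbb Z^3$ that is connected in the sense above, the exterior sites at sup-distance $1$ from it form a nearest-neighbour connected set. For a cluster met by $\gamma$, these sites lie in $\mathcal T$ and are good.

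Replace each excursion of $\gamma$ through a maximal filled cluster by a path along this boundary, and erase loops. We obtain a simple path $\tilde\gamma$ of good edges in $\mathcal T$, of length at most $Cr\log^2r$.

In the closed case, the lifted walk never retreats by more than $C\log^2\ell$. Each closed subwalk therefore has winding number $0$ or $1$, and erasing contractible parts leaves a simple cycle of winding number $1$.

Define
$$\Omega=\sum_{e\in\tilde\gamma\cap\tilde\gamma'}\frac1{m_e},\qquad\Omega_0=\sum_{e\in\gamma\cap\gamma'}\frac1{\tilde m_e}.$$
With $\lambda=C/n$, we have $\Omega_0\le\lambda I$ and $\Omega\le\Omega_0+\lambda\sum_S|S|$. Here $S$ runs over those components of the bad set, with steps of sup-length at most $2$ allowed, that come within sup-distance $1$ of both $\gamma$ and $\gamma'$. Consequently
$$e^\Omega-1\le e^{\Omega_0}-1+e^{\lambda I}\sum_{\mathcal S}\prod_{S\in\mathcal S}(e^{\lambda|S|}-1)\,1(S\text{ bad}).$$
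The sum is over nonempty collections of disjoint subsets of $\mathcal T$, each connected in this sense and close to both paths.

A set close to both $z$ and $z'$ has at least $\max\{1,c|z-z'|\}$ sites. So replacing the indicators by powers of $\delta$ turns the last term into at most $e^{\lambda I}(e^{C\lambda\delta I}-1)$. By (5.4), this has mean at most $C\delta\iota/n$.

Let $R^{(2)}$ be $n/\iota$ times the average of that last term over $\gamma,\gamma'$, and put $R_{\mathcal T}=R^{(1)}+R^{(2)}$. It has the required form. If $R_{\mathcal T}<1$, then by (5.4)
$$\mathbb E(e^\Omega-1)\le\mathbb E\Omega_0+\frac\iota n\Big(\frac Cn+R_{\mathcal T}\Big).\tag{5.5}$$

In a closed tube, $\gamma$ contains a given longitudinal edge with probability at most $(w-2\sqrt\ell)^{-2}$, and a given transverse edge with probability $O(\eta/w^2)$. Since $\mathbb E\Omega_0=\sum_e\mathbb P(e\in\gamma)^2/\tilde m_e$, condition (5.1) implies $\mathbb E(e^\Omega-1)\le\beta^2$. In an open tube the same bound holds with $\beta^2=C/n$.

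**Step 3: moving one particle across each edge.** Take $m_e$ independent fair signs for each good edge $e=(x,y)$ of $\mathcal T$. Let $\mathsf m(\sigma)$ be the product of a factor $\zeta_x$ for each minus sign and $u_{xy}\zeta_y$ for each plus sign. For a function $G(\sigma)$ put $\widehat G=\mathbb E_\sigma[G\,\mathsf m]$. Then
$$\widehat1=f_{\mathcal T},\qquad\|\widehat G\|\le\|G\|_{L^2}.$$

Let $S_e$ be the average of the signs on $e$, negated if $\tilde\gamma$ traverses $e$ backwards. Put
$$G^\pm_\gamma=\prod_{e\in\tilde\gamma}(1\pm S_e),\qquad G^\pm=\mathbb E_\gamma G_\gamma^\pm.$$
The factor $1\pm S_e$ forces one uniformly chosen particle to the forward, respectively backward, end of $e$. The resulting ratios telescope:
$$\widehat{G^+_\gamma}=\exp\Big(-iq\int_{\tilde\gamma}A\Big)\frac{\zeta_{\rm end}}{\zeta_{\rm start}}\,\widehat{G^-_\gamma}.\tag{5.6}$$

Each $G^\pm_\gamma$ has mean $1$. The inner product of $G^+_\gamma$ and $G^+_{\gamma'}$ is the product of $1\pm1/m_e$ over their common edges, with signs given by the relative orientation. It thus differs from $1$ by at most $e^\Omega-1$. The same holds for $G^-$. Hence
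$$\|G^\pm-1\|_{L^2}\le\beta.$$

In a closed tube, (5.6) gives $\widehat{G^+}=u\,\widehat{G^-}$ with $u=e^{-iq\theta}$. Therefore $|u-1|\,\|\widehat{G^-}\|\le2\beta$. Since $\|f_{\mathcal T}\|\le\|\widehat{G^-}\|+\beta$, the first bound in (5.2) follows.

For the second bound, note that $G^+-G^-$ is real. So for real $s$,
$$|1+is(u-1)|\,\|\widehat{G^-}\|\le\|G^-+is(G^+-G^-)\|_{L^2}\le\beta+(1+4s^2\beta^2)^{1/2}.$$
The first factor is at least $1+s\sin q\theta$. Choose $s=\sin(q\theta)/(4\beta^2)$.

In an open tube, the flux $\Phi_\gamma$ between $\tilde\gamma$ and $[x,y]$ satisfies $|\Phi_\gamma|\le C\phi r^{3/2}\log^2r\le n^{-1/2}$ for large $r$. By (5.6), $\zeta_{\mathcal T}\widehat{G^-}$ is the transform of $\mathbb E_\gamma[e^{i\Phi_\gamma}G^+_\gamma]$. The same inner product bound shows that this function is within $\beta+n^{-1/2}$ of $1$ in $L^2$. Thus $\|(\zeta_{\mathcal T}-1)f_{\mathcal T}\|\le2\beta+n^{-1/2}$ if $R_{\mathcal T}<1$. If $R_{\mathcal T}\ge1$, use the trivial bound $2$. ∎

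## 6. Proof of Theorem 1

Fill each layer with $\lfloor\ell/w\rfloor^2$ disjoint closed tubes. The layers of length $d$ together contain
$$s_d=(1+o(1))\frac{d^2\tau\rho L}{nK^2}\tag{6.1}$$
disjoint tubes. Tubes with different $d$ use different edges, so $\mathcal Z\le\prod_{\mathcal T}\|f_{\mathcal T}\|$.

**(a)** Take $q=1$, use only $d=d_0$, and let $K=C/|\theta|$ with $C$ large. The first bound in (5.2) gives $\|f_{\mathcal T}\|\le\frac14+R_{\mathcal T}$. By (3.6) and (5.3), $e^{-2T\mathcal E}\le2^{-s_{d_0}}$. Hence
$$\mathcal E\ge c\,\frac{\tau}{nT}\,\rho L\theta^2.$$
The ratio $\tau/(nT)$ is bounded below independently of $\rho$, and $\rho L\theta^2\ge N\theta^2/L^2$. This proves (a).

**(b)** Take $q=2$, $K=|\theta|^{-3/4}$ and $\eta^2\le\varepsilon c_1$. Write $\bar m_d=\bar p_{de_1}n\le n$. Call a tube *typical* if
$$R_{\mathcal T}\le\varepsilon\qquad\text{and}\qquad\operatorname*{avg}_{e\subset\mathcal T,\ e\parallel e_1}|m_e-\bar m_d|\le\varepsilon c_1n.$$
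We have $1/\tilde m_e\le\bar m_d^{-1}\big(1+|m_e-\bar m_d|/(c_1n)\big)$. For large $n_0$ and small $\theta$, a typical tube therefore satisfies (5.1) with $\beta^2=(1+O(\varepsilon))/(K^2\bar m_d)$.

As $\theta\to0$, the ratio $\theta^2/\beta^2$ is of order $|\theta|^{1/2}$, while $\beta$ is of the smaller order $|\theta|^{3/4}$. So the second bound in (5.2) gives, for small $\theta$,
$$\|f_{\mathcal T}\|\le\exp\big(-(1-O(\varepsilon))\,\theta^2K^2\bar m_d/2\big).$$
Suppose that, for each $d$, at most a fraction $2\varepsilon$ of the tubes is not typical. Then (6.1) and (3.5) give
$$\mathcal Z\le\exp\Big(-(1-O(\varepsilon))\,2\tau\rho L\theta^2\sum_d\bar p_{de_1}\frac{d^2}4\Big)\le e^{-(1-O(\varepsilon))2\tau\rho L\theta^2}.$$

Otherwise, for some $d$, one of the two conditions fails for more than $\varepsilon s_d$ tubes.

* For the first condition, (5.3) bounds the $P_T$-measure of this event by $2^{s_d}(C\delta/\varepsilon)^{\varepsilon s_d}$. This is at most $e^{-s_d}$ for small $\delta$.
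* For the second condition, the event implies $\sum_e|m_e-\bar p_\alpha n|>\varepsilon^2c_1N/2$, and Lemma 5 applies.

Using $\mathcal Z\le1$, (3.4) and (3.6), we conclude that
$$e^{-2\tau\mathcal E}\le e^{-(1-O(\varepsilon))2\tau\rho L\theta^2}+C\exp\Big(2T\mathcal E-\frac{c\tau\rho L|\theta|^{3/2}}n\Big)+e^{-c'N}.$$
We know that $\mathcal E\le\rho L\theta^2$. Since $nT/\tau$ is bounded independently of $\rho$, there is $\theta_\varepsilon>0$ such that the middle term is at most $Ce^{-3\tau\rho L\theta^2}$ for $|\theta|<\theta_\varepsilon$. For large $L$ the first term dominates, so $\mathcal E\ge(1-O(\varepsilon))\rho L\theta^2$. Renaming $\varepsilon$ proves (b). ∎

## 7. Proof of Theorem 2

We use the layers with $d=d_0$. Their plaquette flux $\phi=Bd_0^2\tau$ is comparable to $B/\rho$, hence as small as we wish. We construct a deterministic partition of unity in the variables $\zeta_x$. On the support of each piece, many disjoint open tubes have $\zeta_{\mathcal T}$ away from $1$.

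### 7.1 A decision tree

Fix a smooth partition of unity $g_1,\dots,g_p$ on the circle, with supports in arcs of length $10^{-3}$. Put $C_3=\sum_j\|g_j\|$. To *query* a site $x$ means to branch over $j$, multiply by $g_j(\zeta_x)$, and record the centre $\hat\zeta_x$ of the $j$-th arc.

Call a pair $(x,y)$ *violated* if $|u_{xy}\hat\zeta_y/\hat\zeta_x-1|>1/100$. On the support of the branch we then have $|u_{xy}\zeta_y/\zeta_x-1|\ge1/200$.

Let $r_*$ be the largest power of $4$ with $\phi r_*^2\le10^{-6}$. For large $L$, $\ell$ is divisible by $4r_*$. In one layer, consider the nested partitions into cubes of side $r=4^k$, with $\phi^{-1/4}\le r\le r_*$. There are $J\asymp\log(1/\phi)$ such *levels*. Cubes of side $4r_*$ are used only for comparison.

* The *sample* of a cube of side $r$ consists of the $r$ sites of the grid of spacing $\sqrt r$ in its horizontal midplane.
* Two cubes are *linked* if their levels differ by at most one and they coincide or touch, after replacing the smaller one by its parent when their sizes differ.
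* A cube $Q$ is *singular* if, for some linked cube $Q'$ of the next larger size, more than $1\%$ of the pairs between their samples are violated.

Testing whether $Q$ is singular takes at most $Cr_Q$ queries, where $r_Q$ is its side. Test all cubes of side $r_*$. Then repeatedly test all cubes of the $J$ levels that are linked to a singular cube already found, never querying a site twice.

At a leaf of this tree, let $\mathcal C$ be the set of singular cubes found, and put $\Sigma=\sum_{Q\in\mathcal C}r_Q$. The number of queries is at most $C(\Sigma+\phi\ell^3)$.

**Lemma 7.** *At every leaf, $\Sigma\ge cJ\phi\ell^3$.*

*Proof.* Extend $\hat\zeta$ arbitrarily to the sites not queried. For a cube $Q$ with centre $z_Q$, let $s_Q$ be the phase of the average of $u_{z_Qx}\hat\zeta_x$ over its sample, chosen arbitrarily if the average vanishes. For linked cubes let $\vartheta(Q,Q')\in[-\pi,\pi]$ be an argument of $u_{z_Qz_{Q'}}s_{Q'}/s_Q$, chosen antisymmetrically. All triangles and quadrilaterals used below enclose flux less than $10^{-3}$.

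If $Q$ is not singular and $Q'$ is a linked cube of the next larger size, averaging over pairs gives $|\vartheta(Q,Q')|\le0.05$. Two linked nonsingular cubes of equal size are both linked to the parent of either, so for them $|\vartheta|\le0.11$.

For three mutually linked cubes define
$$2\pi\,\nu(Q,Q',Q'')=\vartheta(Q,Q')+\vartheta(Q',Q'')+\vartheta(Q'',Q)+\operatorname{flux}(z_Q,z_{Q'},z_{Q''}).$$
Then $\nu\in\{0,\pm1\}$, and $\nu=0$ if none of the three cubes is singular. The fluxes through the faces of a tetrahedron sum to zero. So $\nu$ is a $2$-cocycle on the simplicial complex of mutually linked sets of cubes.

Let $\nu'=\nu$ on triangles with a vertex in $\mathcal C$, and $\nu'=0$ on all other triangles. If a tetrahedron has a vertex in $\mathcal C$, then all its singular vertices are in $\mathcal C$, so $\nu'=\nu$ on its faces. Otherwise $\nu'=0$ on its faces. Hence $\nu'$ is also a cocycle.

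Fix a horizontal lattice plane. The cubes of side $r$ meeting it form a periodic square grid. Triangulating this grid by parallel diagonals gives a $2$-cycle $Z_r$. The parent map sends $Z_r$ to $Z_{4r}$. The vertices of any triangle and their parents are mutually linked, so the prism construction shows that $Z_r$ and $Z_{4r}$ are homologous.

Every singular cube of side $r_*$ belongs to $\mathcal C$. Therefore, at every level,
$$\nu'(Z_r)=\nu'(Z_{r_*})=\nu(Z_{r_*})=\frac{\phi\ell^2}{2\pi}.$$
A cube lies in six triangles of $Z_r$. So at each level, at least $\phi\ell^2/(12\pi)$ cubes of $\mathcal C$ meet the plane. Sum over the $\ell$ planes and the $J$ levels. ∎

**Lemma 8.** *At every leaf there are at least $c\Sigma$ disjoint open tubes whose endpoints form violated pairs. Their lengths lie between $\frac12\phi^{-1/4}$ and $8r_*$.*

*Proof.* Let $Q\in\mathcal C$ have side $r$. It has at least $cr^2$ violated pairs with one larger cube. The midplanes of the two cubes are between $r/2$ and $8r$ apart. The difference vectors of the pairs take at most $Cr$ values, so one value occurs at least $cr$ times.

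The corresponding segments are parallel, have bounded slope, and start on a grid of spacing $\sqrt r$. Passing to a suitable coarser subgrid gives at least $c_2r$ disjoint tubes. They lie in a ball $\mathcal B_Q$ of radius $Cr$ around $z_Q$.

Fix a large integer $j$. Choose $\mathcal C'\subset\mathcal C$ with $\sum_{\mathcal C'}r_Q\ge c\Sigma/j$, such that its levels are congruent modulo $j$ and its balls of equal size are disjoint. Among the tubes of $\mathcal C'$, discard each one that meets the ball of a smaller cube of $\mathcal C'$. The remaining tubes are disjoint.

The ball of a cube of side $s$ meets at most $C(1+s^2/r)$ tubes belonging to cubes of side $r>s$. It therefore causes at most $C(J+4^{-j}s)$ discards. This is at most $c_2s/2$ for $j$ large and $\phi$ small, since $s\ge\phi^{-1/4}$. At least $\frac12c_2\sum_{\mathcal C'}r_Q$ tubes remain. ∎

### 7.2 Conclusion

Run the procedure in all layers, one after another. Together they contain $L^3/b^3$ sites. Each leaf of the combined tree has a function $\Pi=\prod_xg_{j(x)}(\zeta_x)$, the product being over its queried sites. By induction on the tree,
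$$\sum_{\rm leaves}\Pi=1,\qquad\sum_{\rm leaves}\prod_x\frac{\|g_{j(x)}\|}{C_3}=1.\tag{7.1}$$
By Lemmas 7 and 8, each leaf has a deterministic family $\mathcal F$ of disjoint open tubes with
$$|\mathcal F|\ge c_3\big(\#\text{queries}+J\phi L^3/b^3\big),$$
such that $|\zeta_{\mathcal T}-1|\ge1/200$ on the support of $\Pi$ for every $\mathcal T\in\mathcal F$.

Choose a smooth function $g_0$ on the circle with $(z-1)g_0(z)=1$ for $|z-1|\ge1/200$. Since $\zeta_{\mathcal T}$ is a unimodular constant times a nontrivial character, $\|g_0(\zeta_{\mathcal T})\|=\|g_0\|$. Moreover,
$$\Pi=\Pi\prod_{\mathcal T\in\mathcal F}g_0(\zeta_{\mathcal T})(\zeta_{\mathcal T}-1).$$
Submultiplicativity, Lemma 6(b) and (5.3) now give
$$\int\mathcal Z\,dP_T\le\sum_{\rm leaves}\Big(\prod_x\|g_{j(x)}\|\Big)\big(Cn^{-1/2}+C\delta\big)^{|\mathcal F|}.$$
Choose $\delta$ and $n_0$ so that $(Cn^{-1/2}+C\delta)^{c_3}\le\min\{1/C_3,1/e\}$. By (7.1), the right side is then at most $\exp(-J\phi L^3/b^3)$.

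Proposition 2 finally yields
$$2T\mathcal E\ge\frac{J\phi L^3}{b^3}-CB\tau N\ge B\tau N\Big(\frac{d_0^2J}n-C\Big).$$
The quantities $n$ and $T/\tau$ are bounded by constants that depend only on $v$, and $J\ge c\log(\rho/B)$. For $B/\rho$ small enough we obtain $\mathcal E\ge cNB\log(\rho/B)$, with $c$ depending only on $v$. Together with Sections 2.2 and 2.3, this proves Theorem 2. ∎

## References

1. E. H. Lieb, R. Seiringer, *Derivation of the Gross–Pitaevskii equation for rotating Bose gases*, Commun. Math. Phys. 264 (2006), 505–537.
2. E. H. Lieb, R. Seiringer, J. Yngvason, *Superfluidity in dilute trapped Bose gases*, Phys. Rev. B 66 (2002), 134529.
3. E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *The Mathematics of the Bose Gas and its Condensation*, Birkhäuser, 2005.
4. P. T. Nam, N. Rougerie, R. Seiringer, *Ground states of large bosonic systems: the Gross–Pitaevskii limit revisited*, Anal. PDE 9 (2016), 459–485.
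5. J.-B. Bru, M. Correggi, P. Pickl, J. Yngvason, *The TF limit for rapidly rotating Bose gases in anharmonic traps*, Commun. Math. Phys. 280 (2008), 517–544.
6. S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. 192 (2020), 893–976; part II, Invent. Math. 232 (2023), 863–994.
7. L. Junge, *Propagation of condensation via Neumann localization in the dilute Bose gas*, arXiv:2603.20776.
8. OpenAI, *Ground-state condensation in the dilute hard-sphere gas*; *A density-uniform condensate bound for dilute Bose gases*; *Quantum depletion and momentum distribution in the dilute hard-sphere Bose gas*; *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*. Preprints, 2026, github.com/openai/math.
9. M. Könenberg, T. Moser, R. Seiringer, J. Yngvason, *Superfluid behavior of a Bose–Einstein condensate in a random potential*, New J. Phys. 17 (2015), 013022.
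10. L. Onsager, Nuovo Cimento 6, Suppl. 2 (1949), 249; R. P. Feynman, *Application of quantum mechanics to liquid helium*, Prog. Low Temp. Phys. 1 (1955), 17–53.
11. E. L. Pollock, D. M. Ceperley, *Path-integral computation of superfluid densities*, Phys. Rev. B 36 (1987), 8343–8352.
12. I. Benjamini, R. Pemantle, Y. Peres, *Unpredictable paths and percolation*, Ann. Probab. 26 (1998), 1198–1211.
13. Y. Peres, A. Sly, *Rigidity and tolerance for perturbed lattices*, arXiv:1409.4490.
14. C. Garban, T. Spencer, *Continuous symmetry breaking along the Nishimori line*, J. Math. Phys. 63 (2022), 093302.
15. B. Simon, *Functional Integration and Quantum Physics*, Academic Press, 1979, Section 15.
16. C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics, Cambridge University Press, 1989, 148–188.
17. Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013), 475–480. The theorem is due to Kesten.
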